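\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MA}{MA}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\renewcommand{\themainthm}{\Alph{mainthm}}
\renewcommand{\themaincor}{\Alph{maincor}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
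\newtheorem{exa}[thm]{Example}

\title[Demailly Approximations are Special]{Demailly Approximations are Special:\\ entropy regularization through multiplier ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Trusiani solved the uniform Yau--Tian--Donaldson Conjecture by constructing Fujita approximations along which the first Riemann--Roch coefficient converges. We extend his theorem from minimal singularities to all closed positive currents of positive volume on a compact K\"ahler manifold whose divisorial part has finitely many components. The approximation is the canonical one, given by multiplier ideals, and the finiteness assumption cannot be removed. The same argument shows that the test configurations which Berman, Boucksom and Jonsson attach to an arbitrary non-Archimedean potential of finite energy converge in entropy. Hence they compute every finite Mabuchi slope. Finally, we show that every big class has a Fujita approximation along which all the Riemann--Roch coefficients converge to the corresponding positive intersection numbers, and we determine all possible limits.
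\end{abstract}

\maketitle

\section{Introduction}

The solution of the uniform Yau--Tian--Donaldson Conjecture in \cite{Tru26a} rests on the following theorem, conjectured by Li \cite{Li21}: a big line bundle $L$ on a projective $n$-fold $X$ has a \emph{Special} Fujita Approximation $(Y_m,L_m)$, meaning that $L_m^n\to\Vol(L)$ and $K_{Y_m}\cdot L_m^{n-1}\to K_X\cdot\langle L^{n-1}\rangle$ \cite[Thm.~B]{Tru26a}. It was extended to big classes on compact K\"ahler manifolds in \cite[Thm.~B]{Tru26b}. Both statements concern currents with minimal singularities. Our main result allows general singularities.

Let $X$ be a compact K\"ahler manifold of dimension $n\ge2$ and let $T$ be a closed positive $(1,1)$-current in a class $\alpha$. Let $p_m\colon Y_m\to X$ be a log resolution of the multiplier ideal $\cJ(mT)$, and write $\cJ(mT)\cdot\cO_{Y_m}=\cO_{Y_m}(-F_m)$. Fix a K\"ahler class $\gamma$ such that all the classes
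\[
P_m:=p_m^*\Big(\alpha+\frac{\gamma}{m}\Big)-\frac{F_m}{m}
\]
are nef (Lemma~\ref{lem:nef}). We call $(Y_m,P_m)$ the \emph{Demailly Approximation} of $T$, and we set $\Vol(T):=\inf_mP_m^n$. This number is at least the non-pluripolar mass of $T$.

\begin{mainthm}[Demailly Approximations are Special]\label{thmA}
Assume that $\Vol(T)>0$ and that $T$ has positive generic Lelong number along only finitely many prime divisors of $X$. Then:
\begin{itemize}
\item[i)] $P_m^n\to\Vol(T)$, and $B\cdot P^{n-1}:=\lim_mB\cdot P_m^{n-1}$ exists for every $(1,1)$-class $B$ on a smooth model $Y\to X$;
\item[ii)] in $\R\cup\{+\infty\}$ we have
\[
\lim_{m\to\infty}K_{Y_m}\cdot P_m^{n-1}=\sup_{Y\to X}K_Y\cdot P^{n-1}.
\]
\end{itemize}
Without the finiteness assumption, (ii) fails already on $\P^2$.
\end{mainthm}

The limit in (ii) is the least possible one. Indeed, relative canonical divisors are effective, so the inequality $\liminf\ge\sup$ holds for any sequence of nef classes with the same limits in (i). The finiteness assumption holds, for instance, if $T$ has locally bounded potentials outside a proper analytic subset.

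If $T$ has minimal singularities, then $K_Y\cdot P^{n-1}=K_X\cdot\langle\alpha^{n-1}\rangle$ for all $Y$, and we recover the two theorems of Trusiani (Section~\ref{sec:5}). His proofs show that $K_{Y_m/X}$ contributes nothing in the limit. For general $T$ it does contribute, and the problem is to show that it contributes no more than what is seen on fixed models.

\subsection*{The Regularization Conjecture in canonical form}
Let $(X,L)$ be a smooth complex polarized variety. To each non-Archimedean potential of finite energy $\varphi\in\cE^{1,\NA}$ with $\varphi\le0$, Berman, Boucksom and Jonsson \cite{BBJ21} attach test configurations $\varphi_m$, by blowing up the multiplier ideals $\cJ(m\varphi)$ on $X\times\C$. These converge strongly to $\varphi$, and they are the main tool in their proof of the Yau--Tian--Donaldson Conjecture for Fano manifolds. The lack of control on their entropy $\mathrm H^\NA$ was an obstacle to using them for constant scalar curvature K\"ahler (cscK) metrics; see \cite{Li22}.

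\begin{mainthm}\label{thmB}
For every $\varphi\in\cE^{1,\NA}$ with $\varphi\le0$, we have $\mathrm H^\NA(\varphi_m)\to\mathrm H^\NA(\varphi)$. The same holds for the non-Archimedean Mabuchi functional $\mathrm M^\NA$.
\end{mainthm}

The Regularization Conjecture of Boucksom and Jonsson \cite[Conj.~2.5]{BJ18}, proved in \cite[Cor.~A]{Tru26a}, asserts that \emph{some} sequence of test configurations has this property. See \cite{FHX26} for klt varieties. In \cite{Tru26a}, convergence of an explicit sequence is proved when $\varphi$ is the envelope of a model. A general $\varphi$ is first replaced by such envelopes, by solving non-Archimedean Monge--Amp\`ere equations \cite[Prop.~6.3]{Li22}, and one then extracts a diagonal sequence. Theorem~\ref{thmB} needs neither step.

\begin{maincor}\label{corA}
Let $U\le0$ be a geodesic ray of finite energy starting at $0$, and let $\varphi_m$ be the test configurations defined by $\cJ(mU)$. If the Mabuchi functional has finite slope along $U$, this slope equals $\lim_m\mathrm M^\NA(\varphi_m)$.

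In particular, if $\Aut(X,L)/\C^*$ is finite and $c_1(L)$ contains no cscK metric, then uniform $K$-stability is violated by the multiplier ideals of a single ray:
\[
\lim_m\mathrm M^\NA(\varphi_m)\le0,\qquad \lim_m\mathrm J^\NA(\varphi_m)=1.
\]
\end{maincor}

\subsection*{The higher Riemann--Roch coefficients}
Special Fujita Approximations control the two leading coefficients of the Hilbert polynomial $\chi(Y,\beta;t):=\int_Ye^{t\beta}\td(Y)$. Our last result treats all of them. A \emph{Fujita Approximation} of a big class $\alpha$ is a sequence of K\"ahler classes $\beta_m$ on models $p_m\colon Y_m\to X$ such that $p_m^*\alpha-\beta_m$ is the class of an effective $\R$-divisor and $\beta_m^n\to\Vol(\alpha)$.

\begin{mainthm}\label{thmC}
Every big class $\alpha$ on a compact K\"ahler manifold of dimension $n\ge2$ has a Fujita Approximation such that
\[
\beta_m^j\cdot\td_{n-j}(Y_m)\longrightarrow\langle\alpha^j\rangle\cdot\td_{n-j}(X)\qquad\text{for all }j=0,\dots,n.
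\]
More precisely, a real polynomial $\sum_{j=0}^nc_jt^j$ is the limit of $\chi(Y_m,\beta_m;t)$ for some Fujita Approximation if and only if
\[
c_n=\frac{\Vol(\alpha)}{n!},\qquad c_{n-1}\le-\frac{K_X\cdot\langle\alpha^{n-1}\rangle}{2(n-1)!},\qquad c_0=\chi(X,\cO_X).
\]
If $\alpha=c_1(L)$, the $\beta_m$ can be taken to be classes of ample $\Q$-line bundles.
\end{mainthm}

Unlike Theorem~\ref{thmA}, this result has no equivariant version in general (Example~\ref{exa:flop}).

\subsection*{Outline of the proof of Theorems~\ref{thmA} and~\ref{thmB}}
Both follow from Proposition~\ref{prop:key}. It states that if the limit $P$ has little entropy above a model $Y$, then so does $P_m$ for large $m$, up to a dimensional factor. Since $Y$ can be taken arbitrarily high, that factor is harmless.

We start from the bound on discrepancies of Trusiani and Boucksom \cite[Prop.~3.1, Prop.~A.1]{Tru26a}, applied on $Y$. It reduces the problem to comparing two volumes to second order. The upper bound is valuative. The lower bound must recover the fractional parts of the Lelong numbers of $mT$ along the divisors of $Y$, which can be arbitrarily close to $1$. We recover them from the restriction theorem for multiplier ideals, applied to an auxiliary big class. That class contains a small multiple of a relative canonical divisor, in the spirit of the deformations used by Darvas and Zhang \cite{DZ25,DZ26}.

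\subsection*{Structure of the paper}
Section~\ref{sec:2} collects the tools. Section~\ref{sec:3} sets up a framework common to Theorems~\ref{thmA} and~\ref{thmB}, and Section~\ref{sec:4} proves the key estimate. These theorems and Corollary~\ref{corA} are deduced in Section~\ref{sec:5}. Section~\ref{sec:6} proves Theorem~\ref{thmC}.

\section{Preliminaries}\label{sec:2}

Let $\cX$ be a compact K\"ahler manifold of dimension $d\ge2$, and set $r:=d-1$.

\subsection{Models and classes}
A \emph{model} is a manifold $Y$ with a projective bimeromorphic morphism $Y\to\cX$. A \emph{class} is a formal sum $N=\beta+D$, where $\beta\in H^{1,1}(\cX,\R)$ and $D$ is an $\R$-divisor on a model. We identify classes with their pull-backs. Every real $(1,1)$-class on a model has such a presentation, and we fix one whenever we choose a class.

For a prime divisor $F$ over $\cX$ we set $\ord_FN:=\ord_FD$. We write $N\le N'$ if $N'-N$ is an effective divisor, and $N\preceq N'$ if $N'-N$ is pseudoeffective. By the negativity lemma, a nef class is $\le$ its push-forward to any model. A family of classes is \emph{bounded} if it is a bounded subset of a finite-dimensional space of classes.

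A nonzero ideal sheaf $\fa$ on a model defines a divisor $Z(\fa)\le0$ by $\ord_FZ(\fa)=-\ord_F\fa$. We denote by $a_Y(F)$ the discrepancy of $F$ over $Y$. Thus $a_\cX(F)=\ord_FK_{Y/\cX}+a_Y(F)$, and $a_Y(F)\ge1$ if $F$ is exceptional over $Y$. For a class $N$ we set
\[
\kappa_Y(N):=K_{W/Y}\cdot N^r,
\]
where $W\to Y$ is any model on which $N$ is defined. By the projection formula this does not depend on $W$.

\subsection{Multiplier ideals}
Let $T$ be a closed positive current, let $J_m:=\cJ(mT)$, and let $\nu(F)$ be the generic Lelong number of $T$ along $F$. By \cite{DEL00}, \cite{BFJ08} and \cite[App.~B]{BBJ21},
\begin{equation}\label{eq:lelong}
J_{m+k}\subset J_mJ_k,\qquad m\nu(F)-a_\cX(F)-1<\ord_FJ_m\le m\nu(F).
\end{equation}
Conversely, a holomorphic function $f$ on an open set is a section of $J_m$ if there is $c>m$ such that
\begin{equation}\label{eq:criterion}
\ord_Ff+a_\cX(F)+1\ge c\,\nu(F)
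\end{equation}
for all prime divisors $F$ over open subsets of its domain.

For an ideal $\fa$ on a model $Y$ and $c\in\Q_{>0}$, the multiplier ideal $\cJ(\fa^c)\subset\cO_Y$ satisfies
\begin{equation}\label{eq:ideal}
\lfloor c\ord_F\fa\rfloor-a_Y(F)\le\ord_F\cJ(\fa^c)\le c\ord_F\fa,
\end{equation}
with equality on the left if $F\subset Y$. We also use the theorems of Skoda and of restriction \cite[\S\S9.5--9.6]{Laz04}, which hold on complex manifolds.

The next lemma is a form of Demailly's regularization theorem \cite{Dem92}; see also \cite{Pop08}. We recall why the loss of positivity is uniform.

\begin{lem}\label{lem:nef}
Let $Y$ be a compact K\"ahler manifold. Every sufficiently large K\"ahler class $\gamma_Y$ has the following properties, for all classes $\beta$ on $Y$.
\begin{itemize}
\item[a)] If $S\in\beta$ is a closed positive current, then $\beta+\gamma_Y+Z(\cJ(S))$ is nef.
\item[b)] If $\beta+cZ(\fa)$ is nef, then $\beta+\gamma_Y+Z(\cJ(\fa^c))$ is nef.
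\end{itemize}
\end{lem}
\begin{proof}
Take finitely many coordinate balls $V_j\Subset V_j'\Subset U_j$ such that the $V_j$ cover $Y$. Write $S=dd^cu_j$ on $U_j$, and let $K_j$ be the Bergman kernel on the diagonal for the weight $e^{-u_j}$ on $U_j$. By H\"ormander's estimate, at each $x\in V_j'$ the value $K_j(x)$ is comparable to the kernel of a small ball of fixed radius around $x$, with constants independent of $u_j$. On such a ball, $u_i-u_j=\log|g|^2$ for a unit $g$. So the functions $\psi_j=\log K_j-u_j$ satisfy $|\psi_i-\psi_j|\le C$ on $V_i'\cap V_j'$, with $C$ independent of $S$.

Choose smooth $\chi_j\le0$ on $V'_j$, equal to $0$ on $V_j$ and to $-C-1$ near $\partial V_j'$. The current $S+dd^c\max_j(\psi_j+\chi_j)$ is bounded below by a fixed smooth form, and it has the singularities of $\cJ(S)$ up to bounded terms. This proves (a).

For (b), add to $\beta$ an arbitrarily small K\"ahler class. On a log resolution of $\fa$, the class $\beta+cZ(\fa)-G$ is then K\"ahler for an arbitrarily small exceptional divisor $G\ge0$. This gives a current $S\in\beta$ with $\cJ(S)=\cJ(\fa^c)$. We apply (a) and pass to the limit.
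\end{proof}

The following bound is due, with other constants, to Trusiani and Boucksom \cite{Tru26a,Tru26b}.

\begin{lem}\label{lem:discrepancy}
If $F$ is a prime divisor on the normalized blow-up of $\fa\subset\cO_Y$, then $a_Y(F)\le r\,(\ord_F\fa-\ord_F\cJ(\fa))$.
\end{lem}
\begin{proof}
Let $\rho\colon Y'\to Y$ be the normalized blow-up and let $q\colon W\to Y'$ be a log resolution. The ideal $\cJ(\fa^j)$ is the direct image by $\rho$ of $q_*\cO(K_{W/Y})\otimes\cO(jZ(\fa))$. This sheaf is $\rho$-generated for $j\gg0$, so $\ord_F\cJ(\fa^j)=j\ord_F\fa-a_Y(F)$. On the other hand, Skoda's theorem and subadditivity give $\cJ(\fa^j)=\fa^{j-r}\cJ(\fa^r)\subset\fa^{j-r}\cJ(\fa)^r$.
\end{proof}

\subsection{Volumes and restricted volumes}
We write $E_{nK}(D)$ for the non-K\"ahler locus of a big class $D$, and $\widetilde F$ for the strict transform of $F$ on a sufficiently high model. For rational classes the next theorem is contained in \cite{BFJ09,ELMNP09}. In general it combines \cite{Bou02,WN24,Vu23} with Tosatti's transcendental Morse inequality \cite{Tos26}.

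\begin{thm}\label{thm:vol}
Let $D$ be a big class on a compact K\"ahler $d$-fold $W$.
\begin{itemize}
\item[a)] The function $\Vol^{1/d}$ is concave and $C^1$ on the big cone, and the differential of $\Vol$ at $D$ is $d\langle D^r\rangle$. In particular $\langle D^r\rangle\cdot D=\Vol(D)$. For nef classes $A,B$ we have $\Vol(A-B)\ge A^d-dA^r\cdot B$.
\item[b)] Every Fujita Approximation $(Q_l)$ of $D$ satisfies $Q_l^r\cdot B\to\langle D^r\rangle\cdot B$ for all classes $B$ on $W$.
\item[c)] If $F\subset E_{nK}(D)$ is a prime divisor, then $\langle D^r\rangle\cdot F=0$.
\item[d)] There is a Fujita Approximation such that each $D-Q_l$ is an effective $\Q$-divisor lying over $E_{nK}(D)$, and $Q_l^r\cdot\widetilde F\to\langle D^r\rangle\cdot F$ for all smooth prime divisors $F\not\subset E_{nK}(D)$.
\end{itemize}
If $D$ is a $\Q$-line bundle, the normalized moving parts of $|lD|$, with $l$ large and divisible, are semiample classes with the properties in (b) and (d).
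\end{thm}

We need two consequences. The first is a form of Diskant's inequality \cite{BFJ09}.

\begin{lem}\label{lem:vol}
\begin{itemize}
\item[a)] Let $N\preceq A$ be nef and big classes with $N^d\ge(1-\eta^d)A^d$, where $0<\eta<1$. Then $(1-\eta)A\preceq N$.
\item[b)] Let $D$ be big, let $A$ and $A-D$ be nef, and let $\Delta\ge0$ be a divisor. Put $x=A^r\cdot\Delta/\Vol(D)$. Then
\[
\Vol(D+\Delta)\le(1+x)^d\Vol(D),\qquad\langle(D+\Delta)^r\rangle\cdot\Delta\le(1+x)^rA^r\cdot\Delta.
\]
\end{itemize}
\end{lem}
\begin{proof}
(a) We have $N-tA\preceq(1-t)A$. So, as long as $N-tA$ is big, its volume has derivative at least $-d(1-t)^rA^d$. The volume is therefore at least $((1-t)^d-\eta^d)A^d$, which is positive for $t<1-\eta$.

(b) We may assume that the components $F$ of $\Delta$ are smooth. If $F\not\subset E_{nK}(D)$, then $(A-Q_l)|_{\widetilde F}$ is pseudoeffective for $Q_l$ as in Theorem~\ref{thm:vol}(d). Together with Theorem~\ref{thm:vol}(c), this gives $\langle D^r\rangle\cdot\Delta\le A^r\cdot\Delta$. Thus $g(t)=\Vol(D+t\Delta)$ satisfies $g'(0)\le dx\,g(0)$. Concavity of $g^{1/d}$ gives $g(1)\le(1+x)^dg(0)$ and $g'(1)\le(g(1)/g(0))^{r/d}g'(0)$.
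\end{proof}

\subsection{Non-Archimedean potentials}\label{ssec:NA}
Let $(X,L)$ be a smooth polarized $n$-fold and set $V=L^n$. We recall some facts from \cite[\S\S5--6]{BBJ21} and \cite{BJ22,BJ25a,BJ23}.

A potential $\varphi\le0$ in $\cE^{1,\NA}$ determines a maximal geodesic ray, hence an $S^1$-invariant closed positive current $T$ on the product of $X$ with the unit disc. Its Lelong numbers vanish away from the central fibre. Along invariant divisors over the central fibre they are given by $\varphi$. The ideals $J_m=\cJ(mT)$, also written $\cJ(m\varphi)$, extend to $\C^*$-invariant ideals on $X\times\P^1$ cosupported on the central fibre. There is an integer $m_0$ such that $J_m\otimes(m+m_0)L$ is globally generated on $X\times\C$ for all $m$. One sets
\[
\varphi_m:=\frac{1}{m+m_0}\log|J_m|\ \ge\ \varphi.
\]
The subsequence $\varphi_{2^j}$ decreases to $\varphi$. By \eqref{eq:lelong}, $\varphi_m\le\varphi_k$ for fixed $k$ and $m\gg0$. Hence $\varphi_m\to\varphi$ strongly.

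The strong topology is defined by a metric $d_1$, and $d_1(\psi,\psi')=\mathrm E^\NA(\psi')-\mathrm E^\NA(\psi)$ if $\psi\le\psi'$. The energy pairing, which extends the intersection product on compactified test configurations, is strongly continuous. So are $\mathrm J^\NA$ and $\mathrm M^\NA-\mathrm H^\NA$. The entropy $\mathrm H^\NA(\psi)=\int A_X\MA(\psi)$ is lower semicontinuous.

For snc test configurations $W\to Y$, put $K^{\log}_{W/Y}=K_{W/Y}+W_{0,\mathrm{red}}-Y_{0,\mathrm{red}}$. Then $0\le K^{\log}_{W/Y}\le K_{W/Y}$. The piecewise linear function attached to $K^{\log}_{Y/X\times\P^1}$ is at most the log discrepancy $A_X$. Its integral against $\MA(\psi)$ equals $\mathrm H^\NA(\psi)$ when $\psi$ is determined on $Y$.

\section{Admissible sequences}\label{sec:3}

In this section and the next we treat two settings at once.
\begin{itemize}
\item[(I)] $\cX=X$, and $T,\alpha,\gamma$ are as in Theorem~\ref{thmA}. We set $P^d:=\Vol(T)>0$.
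\item[(II)] $\cX=X\times\P^1$, the current $T$ is as in \S\ref{ssec:NA}, $\alpha=c_1(L)$ and $\gamma=m_0\alpha$. We set $P^d:=dV\,\mathrm E^\NA(\varphi)$.
\end{itemize}
In (II), models are $\C^*$-equivariant and are isomorphisms away from the central fibre $\cX_0$. Classes are sums of a multiple of $\alpha$ and a \emph{vertical} divisor, that is, one supported over $\cX_0$. We call a class $N$ nef if $N+b\cX_0$ is nef in the usual sense for $b\gg0$. Adding $b\cX_0$ does not change intersection numbers with a vertical divisor.

In both settings, $\Delta\cdot N_1\cdots N_r\ge0$ if $\Delta\ge0$ and the $N_i$ are nef. Consequently, for nef classes $N\le N'$,
\begin{equation}\label{eq:mono}
0\le(N'-N)\cdot N^r\le N'^d-N^d.
\end{equation}
In both settings, each model has only finitely many prime divisors with $\nu>0$. We put
\[
M_m:=m\alpha+\gamma+Z(J_m),\qquad P_m:=M_m/m.
\]
These classes are nef.

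\begin{defi}
A sequence of nef classes $N_m=\beta_m+D_m$ is \emph{admissible} if:
\begin{itemize}
\item[a)] $\beta_m-m\alpha$ is bounded, and there are a divisor $B$ and a constant $C$ such that
\[
\ord_FN_m\le-m\nu(F)+\ord_FB+Ca_\cX(F)\qquad\text{for all $m$ and $F$};
\]
\item[b)] $\liminf_mN_m^d/m^d\ge P^d$.
\end{itemize}
\end{defi}

The next lemma is a version of the intersection theory of nef $b$-divisors \cite{DF22}.

\begin{lem}\label{lem:conv}
The sequence $(M_m)$ is admissible and $P_m^d\to P^d$. For fixed classes $B_i$ and admissible sequences $N_m^{(1)},\dots,N_m^{(j)}$, the limit
\[
P^j\cdot B_1\cdots B_{d-j}:=\lim_m m^{-j}N_m^{(1)}\cdots N_m^{(j)}\cdot B_1\cdots B_{d-j}
\]
exists and does not depend on the sequences. Moreover $P_k\cdot P^r\to P^d$ as $k\to\infty$.
\end{lem}
\begin{proof}
The sequence $(M_m)$ satisfies (a) by \eqref{eq:lelong}, with $C=2$ and $B$ the sum of the prime divisors of $\cX$ with $\nu>0$. It satisfies (b) by definition in (I), and by strong convergence in (II).

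Let $(N_m)$ be admissible and fix $k$. Let $W$ be a model on which $B$ and $Z(J_k)$ are defined. The negativity lemma and \eqref{eq:lelong} give
\begin{equation}\label{eq:upperk}
N_m\le\beta_m+\frac mkZ(J_k)+B+CK_{W/\cX}.
\end{equation}

In (I), let $A=P_k+\omega$, where $\omega$ is an arbitrarily small K\"ahler class on $W$. Then $N_m/m\preceq A$ for $m\gg0$. It follows that $N_m^d/m^d\to P^d$, and in particular $P_m^d\to P^d$. Given $\eta>0$, take $k$ large and then $\omega$ small. Lemma~\ref{lem:vol}(a) gives
\[
(1-\eta)A\preceq N_m/m\preceq A\qquad(m\gg0).
\]
Intersection numbers of nef classes are monotone for $\preceq$, and every class is a difference of nef classes. So the limits exist and are independent of the sequences. Finally $P^d\le P_k\cdot P^r\le P_k^d$.

In (II), divide $N_m$ by its coefficient of $\alpha$, which is $m+O(1)$. This gives a psh potential $\psi_m$. By \eqref{eq:upperk}, $\psi_m\le\varphi_k+o(1)$ uniformly. By (b), $\liminf\mathrm E^\NA(\psi_m)\ge\mathrm E^\NA(\varphi)$. Hence
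\[
\limsup_md_1(\psi_m,\varphi)\le2\big(\mathrm E^\NA(\varphi_k)-\mathrm E^\NA(\varphi)\big).
\]
Thus $\psi_m\to\varphi$ strongly, and the lemma follows from the continuity of the energy pairing.
\end{proof}

In particular, adding a bounded family of nef classes preserves admissibility.

\begin{lem}\label{lem:concave}
Let $(N_m)$, $(N_m')$ and $(N_m'')$ be admissible. Assume that $N_m'-N_m$ is a divisor and that $N_m-N_m''$ is bounded. If $(N_m'-N_m)\cdot(N_m'')^r\le c_mm^r$ for a bounded real sequence $c_m$, then
\[
(N_m')^d-N_m^d\le d\,c_mm^r+o(m^r).
\]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:conv}, $(N_m'-N_m)\cdot(N_m'')^j\cdot(N_m-N_m'')^{r-j}=o(m^{j+1})$. Using this for $j<r$, we get $(N_m'-N_m)\cdot N_m^r\le(c_m+o(1))m^r$.

In (I), we conclude by the Khovanskii--Teissier inequality $(N_m')^d\le(N_m'\cdot N_m^r)^d/(N_m^d)^r$, since $N_m^d\sim m^dP^d$. In (II), we conclude by the concavity of $\mathrm E^\NA$, which gives $(N_m')^d-N_m^d\le d\,(N_m'-N_m)\cdot N_m^r$.
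\end{proof}

\section{Upper bound on the entropy above a model}\label{sec:4}

Call a model $Y$ \emph{good} if its prime divisors $E_1,\dots,E_s$ with $\nu>0$ form an snc divisor. In (II) we also ask that the central fibre have snc support. Every model is dominated by a good one. Set
\[
e_Y:=\sup_{W\to Y}K_{W/Y}\cdot P^r\in[0,+\infty].
\]
We have $e_\cX=K_{Y/\cX}\cdot P^r+e_Y$. So if $e_\cX<+\infty$, there are good models with $e_Y$ arbitrarily small.

\begin{prop}\label{prop:key}
For every good model $Y$, we have $\limsup_m\kappa_Y(P_m)\le5d^2e_Y$.
\end{prop}
\begin{proof}
We may assume that $e:=e_Y$ is finite. Write $\pi\colon Y\to\cX$ and $K:=K_{Y/\cX}$, and fix a $\pi$-very ample line bundle $\Gamma$. Choose a K\"ahler class $\gamma_Y$ on $Y$, rational in (II), so large that Lemma~\ref{lem:nef} applies and that the classes
\begin{equation}\label{eq:gamma}
\gamma_Y-\gamma-K-j\Gamma\quad(0\le j\le r),\qquad\gamma_Y+E_i\quad(1\le i\le s)
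\end{equation}
are K\"ahler. From now on $m$ is large, most objects depend on $m$, and the symbols $o$ and $O$ refer to $m\to\infty$. Put
\[
\theta_i:=m\nu(E_i)-\lfloor m\nu(E_i)\rfloor,\qquad\Theta:=\sum_i\theta_iE_i.
\]

\smallskip
\textbf{Step 1: Reduction to a comparison of volumes.}
Set
\[
M':=m\alpha+\gamma+\gamma_Y+Z\big(\cJ(J_m\cdot\cO_Y)\big).
\]
This class is nef by Lemma~\ref{lem:nef}. By \eqref{eq:ideal},
\begin{equation}\label{eq:Mprime}
0\le\ord_F(M'-M_m-\gamma_Y)\le a_Y(F).
\end{equation}
So $M'$ is admissible. The class $M_m$ comes from the normalized blow-up of $J_m\cdot\cO_Y$. Hence only the prime divisors of that blow-up contribute to $\kappa_Y(M_m)$. Lemma~\ref{lem:discrepancy} and \eqref{eq:mono} give
\begin{equation}\label{eq:step1}
\kappa_Y(M_m)\le r\,(M'-M_m-\gamma_Y)\cdot M_m^r\le r\big(M'^d-(M_m+\gamma_Y)^d\big).
\end{equation}

\smallskip
\textbf{Step 2: An upper bound for $M'$.}
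For every $F$ we have
\[
-\ord_FJ_m\le-m\nu(F)+\ord_F(K+\Theta)+2a_Y(F).
\]
If $F\subset Y$, this follows from \eqref{eq:lelong} because $\ord_FJ_m$ is an integer. Otherwise it follows from \eqref{eq:lelong} and $a_Y(F)\ge1$. Combine it with \eqref{eq:Mprime} and $\ord_FJ_k\le k\nu(F)$. On any model $W\to Y$ carrying $M'$ and $P_k$, we get
\[
M'\le m(P_k-\gamma/k)+\gamma+\gamma_Y+K+\Theta+3K_{W/Y}.
\]
Intersecting with $P^r$ and letting $k\to\infty$ gives
\begin{equation}\label{eq:step2}
M'\cdot P^r\le mP^d+(\gamma+\gamma_Y+K+\Theta)\cdot P^r+3e.
\end{equation}

\smallskip
\textbf{Step 3: An auxiliary big class.}
Choose rational numbers $0<\eps<1/m$ and $0<\delta<\eps/(2m)$ such that $\mu:=m+\eps$ satisfies $\mu\nu(E_i)<\lfloor m\nu(E_i)\rfloor+1$ for all $i$. For $k\ge1$ put
\[
S_k:=\frac\mu kZ(J_k)=\mu\Big(P_k-\alpha-\frac\gamma k\Big),\qquad R_k:=m\alpha+\gamma+\gamma_Y+S_k.
\]
For fixed $m$, we have $-\ord_{E_i}S_k\to\mu\nu(E_i)$ as $k\to\infty$. By Lemma~\ref{lem:conv},
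\[
\lim_kR_k\cdot P_k^r=mP^d+(\gamma+\gamma_Y)\cdot P^r+\eps(P^d-\alpha\cdot P^r),\qquad
\lim_k\lim_l\,(S_k-S_l)\cdot P_l^r=0.
\]
Using \eqref{eq:step2}, we can therefore choose $k>\mu/\delta$, then a log resolution $W\to Y$ of $J_k$ and $\sum E_i$, and then a multiple $l$ of $k$, such that
\begin{gather}
m\nu(E_i)\le-\ord_{E_i}S_k<\lfloor m\nu(E_i)\rfloor+1,\label{eq:choice1}\\
(M'-R_k)\cdot P_k^r\le(K+\Theta)\cdot P^r+3e+o(1),\label{eq:choice2}\\
(S_k-S_l+\delta K_{W/Y})\cdot P_l^r\le\delta\,(e+1/m).\label{eq:choice3}
\end{gather}
Set
\[
\Lambda:=m\alpha+\gamma+K-\gamma_Y,\qquad D:=\Lambda+S_k+\delta K_{W/Y}.
\]
By \eqref{eq:gamma}, the three classes $R_k-\mu P_k$, $\mu P_k-(\Lambda+S_k)$ and $\mu P_l-(\Lambda+S_l)$ are bounded and K\"ahler on $Y$. As sequences indexed by $m$, the classes $\mu P_k$, $\mu P_l$ and $R_k$ are admissible, by \eqref{eq:lelong} and Lemma~\ref{lem:conv}. Note also that $S_l\le S_k$ by subadditivity.

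In (I), the Morse inequality of Theorem~\ref{thm:vol}(a) gives
\begin{equation}\label{eq:big}
\Vol(D)\ge\Vol(\Lambda+S_l)\ge m^dP^d-o(m^d).
\end{equation}
In (II), whenever we use volumes, positive products or non-K\"ahler loci, we first add $b\cX_0$ to $\Lambda$, $D$, $\mu P_k$ and $\mu P_l$. We take the integer $b$ so large that the last two become nef in the usual sense, that $\Vol(\Lambda+S_l+b\cX_0)\ge m^d$, and that $D+b\cX_0$ has vertical stable base locus. We omit $b$ from the notation.

Apply Lemma~\ref{lem:vol}(b) to the big class $\Lambda+S_l$, the nef class $\mu P_l$ and the divisor $\Delta=S_k-S_l+\delta K_{W/Y}$. Here $\Delta\ge\delta K_{W/Y}$ and $x=o(1)$. Using \eqref{eq:choice3} and dividing by $\delta$, we obtain
\begin{equation}\label{eq:entD}
\langle D^r\rangle\cdot K_{W/Y}\le(e+o(1))\,m^r.
\end{equation}

\smallskip
\textbf{Step 4: A Fujita Approximation of $D$.}
Let $E_i^W\subset W$ be the strict transform of $E_i$. Let $I$ be the set of indices with $E_i^W\not\subset E_{nK}(D)$. By Theorem~\ref{thm:vol} there is a nef class $Q\le D$ such that
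\begin{gather}
Q^d\ge\Vol(D)-1,\qquad(D-Q)\cdot Q^r\le1,\qquad|Q^r\cdot\Theta-\langle D^r\rangle\cdot\Theta|\le1,\label{eq:Q1}\\
\ord_{E_i}Q=\ord_{E_i}D,\qquad Q^r\cdot\widetilde E_i\ge\langle D^r\rangle\cdot E_i^W-1\qquad(i\in I).\label{eq:Q2}
\end{gather}
In (I) we take $Q$ K\"ahler on some model. In (II) we take a normalized moving part of $D+b\cX_0$, and subtract $b\cX_0$ from it afterwards. In both cases $Q-\Lambda$ is a $\Q$-divisor which is semiample over $Y$, and its push-forward to $Y$ is $\le0$. Hence
\[
Q=\Lambda+cZ(\fa)
\]
for an ideal $\fa\subset\cO_Y$ and some $c\in\Q_{>0}$.

We claim that $Q$ is admissible. Condition (a) follows from $Q\le D$. In (I), condition (b) follows from \eqref{eq:big}. In (II), let $m'=m+O(1)$ be the coefficient of $\alpha$ in $\Lambda$, and put $N_0=m'M_k/(k+m_0)$. This class is nef, and $N_0^d=m^dP^d+o(m^d)$. For a constant $C$ independent of $m$,
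\[
N_0\le\Lambda+S_k+\Delta_0,\qquad\Delta_0:=C\cX_0-\frac CkZ(J_k)\ge0.
\]
Moreover $(\mu P_k)^r\cdot\Delta_0=O(m^r)$ by Lemma~\ref{lem:conv}. Lemma~\ref{lem:vol}(b) now gives
\[
(N_0+b\cX_0)^d\le\Vol(\Lambda+S_k+b\cX_0)+O(m^r)\le(Q+b\cX_0)^d+O(m^r).
\]
Since $Q-N_0$ is vertical, $Q^d\ge N_0^d-O(m^r)$. This proves the claim.

\smallskip
\textbf{Step 5: A lower bound for $M_m$.}
Set
\[
\fb:=\cJ(\fa^c)\subset\cO_Y,\qquad N:=\Lambda+\gamma_Y+Z(\fb)=m\alpha+\gamma+K+Z(\fb).
\]
The class $N$ is nef by Lemma~\ref{lem:nef}. We show that
\begin{equation}\label{eq:sandwich}
Q+\gamma_Y\le N\le M_m,
\end{equation}
which implies that $N$ is admissible. The first inequality is \eqref{eq:ideal}.

For $1\le j\le r$, the class $cZ(\fa)-j\Gamma=Q-\Lambda-j\Gamma$ is nef over $\cX$, by \eqref{eq:gamma}. Relative Kawamata--Viehweg vanishing gives $R^j\pi_*\big(\fb\otimes\cO(K-j\Gamma)\big)=0$. By Castelnuovo--Mumford regularity, $\fb\otimes\cO(K)$ is $\pi$-generated. So the second inequality in \eqref{eq:sandwich} follows once we prove that $\pi_*(\fb\otimes\cO(K))\subset J_m$.

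A local section $f$ of this direct image is a holomorphic function. Write $A(F)=a_\cX(F)+1$. By \eqref{eq:ideal}, the inequality $Q\le D$, and \eqref{eq:lelong},
\[
\ord_Ff+A(F)>c\ord_F\fa\ge\frac\mu k\ord_FJ_k-\delta A(F)\ge\mu\nu(F)-2\delta A(F).
\]
Thus $(1+2\delta)(\ord_Ff+A(F))\ge\mu\nu(F)$ for all $F$. Since $\mu/(1+2\delta)>m$, criterion \eqref{eq:criterion} shows that $f\in J_m$.

\smallskip
\textbf{Step 6: Recovering the fractional parts.}
Fix $i\in I$ and write $E=E_i$. By \eqref{eq:Q2} and \eqref{eq:choice1}, we have $c\ord_E\fa=q+\theta'$, where $q=\lfloor m\nu(E)\rfloor$ and $\theta_i\le\theta'<1$. Let $\fa'$ be obtained from $\fa$ by removing its fixed part along $E$. Then
\[
\fb=\cO_Y(-qE)\cdot\fb',\qquad\fb':=\cJ\big(\cO_Y(-E)^{\theta'}\cdot\fa'^c\big).
\]
In particular, the effective divisor $N-Q-\gamma_Y$ has coefficient $\theta'\ge\theta_i$ along $E$.

Since $\theta'<1$, the restriction theorem \cite[Cor.~9.5.6]{Laz04} gives $\cJ\big((\fa'\cO_E)^c\big)\subset\fb'\cO_E$. By \eqref{eq:ideal} on the manifold $E$, the restriction of $Z(\fb')-cZ(\fa')$ to $\widetilde E$ is effective. Now
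\[
N-Q=(\gamma_Y+\theta'E)+\big(Z(\fb')-cZ(\fa')\big),
\]
and the first summand is nef by \eqref{eq:gamma}. Therefore $N^r\cdot\widetilde E\ge Q^r\cdot\widetilde E$. Summing over $I$, and using \eqref{eq:Q2} and Theorem~\ref{thm:vol}(c), we get
\[
(N-Q-\gamma_Y)\cdot N^r\ge\sum_{i\in I}\theta_i\,Q^r\cdot\widetilde E_i\ge\sum_{i=1}^s\theta_i\,\langle D^r\rangle\cdot E_i^W-s.
\]
The pair $(Y,\sum E_i)$ is log canonical. So $\ord_F\Theta\le1+a_Y(F)\le2a_Y(F)$ for $F$ exceptional over $Y$, that is, $\sum\theta_iE_i^W\ge\Theta-2K_{W/Y}$. By \eqref{eq:entD}, \eqref{eq:Q1} and the admissibility of $Q$, we conclude that
\begin{equation}\label{eq:gain}
(N-Q-\gamma_Y)\cdot N^r\ge\big(\Theta\cdot P^r-2e-o(1)\big)m^r.
\end{equation}

\smallskip
\textbf{Step 7: Conclusion.}
We have $R_k-Q-2\gamma_Y=(D-Q)-K-\delta K_{W/Y}$. So \eqref{eq:Q1} and Lemma~\ref{lem:conv} give
\begin{equation}\label{eq:orth}
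(R_k-Q-2\gamma_Y)\cdot Q^r\le\big(-K\cdot P^r+o(1)\big)m^r.
\end{equation}
Applying Lemma~\ref{lem:concave} to \eqref{eq:choice2}, \eqref{eq:orth} and \eqref{eq:gain} in turn, we find
\begin{align*}
M'^d-R_k^d&\le d\,\big((K+\Theta)\cdot P^r+3e+o(1)\big)m^r,\\
R_k^d-(Q+2\gamma_Y)^d&\le d\,\big(-K\cdot P^r+o(1)\big)m^r,\\
(Q+2\gamma_Y)^d-(N+\gamma_Y)^d&\le d\,\big(-\Theta\cdot P^r+2e+o(1)\big)m^r.
\end{align*}
Also $(N+\gamma_Y)^d\le(M_m+\gamma_Y)^d$ by \eqref{eq:sandwich}. Adding these four inequalities gives
\[
M'^d-(M_m+\gamma_Y)^d\le(5de+o(1))\,m^r.
\]
The proposition follows from \eqref{eq:step1}.
\end{proof}

\section{Special Approximations and the Regularization Conjecture}\label{sec:5}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Part (i) is Lemma~\ref{lem:conv}. For every model $Y$,
\[
K_{Y_m}\cdot P_m^{n-1}=K_Y\cdot P_m^{n-1}+\kappa_Y(P_m),\qquad\kappa_Y(P_m)\ge0.
\]
So the lower limit of the left side is at least $\tau:=\sup_YK_Y\cdot P^{n-1}$. If $\tau<+\infty$, then $e_X<+\infty$. By Proposition~\ref{prop:key}, the upper limit is at most $\tau+5n^2e_Y$ for every good $Y$, and $e_Y$ can be made arbitrarily small. This proves (ii). The last assertion is Example~\ref{exa:lines}.
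\end{proof}

Let us recover the existence of Special Fujita Approximations. Let $\alpha$ be big. Exceptional divisors have zero intersection with $\langle\alpha^{n-1}\rangle$ by Theorem~\ref{thm:vol}(c). So we may pass to a model and assume that $\alpha=\omega+E$, with $\omega$ a K\"ahler class and $E\ge0$ a divisor. Take $T\in\alpha$ with minimal singularities and $\gamma=m_0\omega$ with $m_0\gg0$. Then $T$ has locally bounded potentials off $E$, and $\Vol(T)\ge\Vol(\alpha)$. Since
\[
(m+m_0)\alpha=M_m+m_0E-Z(J_m),
\]
the nef classes $M_m/(m+m_0)$ become a Fujita Approximation after arbitrarily small perturbations. By Theorem~\ref{thm:vol}(b) and (c), $K_Y\cdot P^{n-1}=K_X\cdot\langle\alpha^{n-1}\rangle$ for all $Y$. So Theorem~\ref{thmA} shows that this approximation is Special.

\begin{exa}\label{exa:lines}
For $j\ge1$ put $m_j=8^j$ and $q_j=4^j$. The curve
\[
(x^{q_j}-y^{q_j})(y^{q_j}-z^{q_j})(z^{q_j}-x^{q_j})=0
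\]
in $\P^2$ consists of $3q_j$ lines and has $q_j^2$ triple points. Inductively choose a translate $C_j$ of it which has no line in common with $\bigcup_{i<j}C_i$, and whose triple points avoid that curve. Let $H$ be the class of a line, and set
\[
T:=\omega_{\mathrm{FS}}+\sum_{j\ge1}\frac{2}{3m_j}[C_j]\in3H.
\]
Then $\Vol(T)\ge1$. By \eqref{eq:lelong} and dominated convergence, the push-forward of $P_m$ to any model $Y$ converges to $H$. Hence $K_Y\cdot P=-3$ for all $Y$.

On the other hand, $m_jT$ has Lelong number at least $2$ at each triple point of $C_j$. The divisorial zeros of $\cJ(m_jT)$ lie in $\bigcup_{i<j}C_i$. So these $q_j^2$ points are isolated zeros of $\cJ(m_jT)$, and the exceptional curve of the blow-up of each of them has intersection at least $1$ with $M_{m_j}$. Therefore $\kappa_{\P^2}(P_{m_j})\ge q_j^2/m_j=2^j$, and $K_{Y_m}\cdot P_m$ is unbounded.
\end{exa}

\begin{proof}[Proof of Theorem~\ref{thmB}]
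By lower semicontinuity, it is enough to show that $\limsup\mathrm H^\NA(\varphi_m)\le\mathrm H^\NA(\varphi)$ when the right side is finite. We work in setting (II). For a good model $Y$, \S\ref{ssec:NA} gives $K^{\log}_{Y/\cX}\cdot P^n\le V\,\mathrm H^\NA(\varphi)$. Since $K_{Y/\cX}\le K^{\log}_{Y/\cX}+\cX_0$, it follows that $e_\cX\le V(\mathrm H^\NA(\varphi)+1)<+\infty$.

On a good model $W\to Y$ carrying $P_m$, we have
\[
\Big(1+\frac{m_0}m\Big)^nV\,\mathrm H^\NA(\varphi_m)=\big(K^{\log}_{Y/\cX}+K^{\log}_{W/Y}\big)\cdot P_m^n\le K^{\log}_{Y/\cX}\cdot P_m^n+\kappa_Y(P_m).
\]
Proposition~\ref{prop:key} yields
\[
\limsup_m\mathrm H^\NA(\varphi_m)\le\mathrm H^\NA(\varphi)+5(n+1)^2e_Y/V,
\]
and we let $e_Y\to0$. The statement for $\mathrm M^\NA$ follows because $\mathrm M^\NA-\mathrm H^\NA$ is strongly continuous.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corA}]
A geodesic ray with finite Mabuchi slope is maximal \cite[Thm.~1.1]{Li22}. The Mabuchi slope of a maximal ray equals $\mathrm M^\NA(\varphi)$, where $\varphi$ is its non-Archimedean potential \cite{BJ25b,DZ25}. So the first assertion follows from Theorem~\ref{thmB}.

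Suppose that $\Aut(X,L)/\C^*$ is finite and that there is no cscK metric. By \cite{CC21}, there is a non-trivial geodesic ray along which the Mabuchi functional is non-increasing. Normalize it so that $\sup U_t=0$ and the Monge--Amp\`ere energy has slope $-1$. By maximality $\mathrm J^\NA(\varphi)=1$, and we conclude by the continuity of $\mathrm J^\NA$.
\end{proof}

\section{Approximating all the Riemann--Roch coefficients}\label{sec:6}

A \emph{local modification} consists of a projective birational morphism $X'\to\C^n$, with $X'$ smooth, which is an isomorphism away from $0$, together with a $\Q$-divisor $F$ over $0$ such that $-F$ is relatively ample. We attach to it the polynomial
\[
p(t):=\int_{X'}(1-e^{-tF})\td(X')=\sum_{j=1}^np_jt^j.
\]
For $t$ large and divisible, $p(t)$ is the colength of the direct image of $\cO(-tF)$. The blow-up of $0$ gives $p(t)=\binom{t+n-1}{n}$, for which every $p_j$ is positive.

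\begin{lem}\label{lem:negative}
For $1\le j\le n-2$ there is a local modification with $p_j<0$.
\end{lem}
\begin{proof}
Put $c=n-j\ge2$. Blow up $0$, with exceptional divisor $E\simeq\P^{n-1}$ and hyperplane class $H=-E|_E$. Then blow up a smooth complete intersection $\Sigma\subset E$ of $c-1$ hypersurfaces of degree $q$, with exceptional divisor $E'$. The centre $\Sigma$ has dimension $j$, degree $q^{c-1}$ and conormal bundle $\mathcal N^*=\cO(1)\oplus\cO(-q)^{\oplus(c-1)}$.

The divisor $-qE-E'$ is relatively generated. So $F=E+\eps E'$ defines a local modification for rational $0<\eps<1/q$. We have
\[
p(t)=\binom{t+n-1}{n}+\Phi(t,\eps t),\qquad
\Phi(t,u):=\sum_{0\le i<u}\chi\big(\Sigma,S^i\mathcal N^*\otimes\cO(t)\big).
\]
Here $\Phi$ is a polynomial which vanishes at $u=0$. By Riemann--Roch on $\Sigma$, its coefficient of $u^bt^{j-b}$ is $O(q^{c-1+b})$.

The bundle $\bigoplus_{i<u}S^i\mathcal N^*$ has rank $\binom{u+c-1}{c}$ and first Chern class $\binom{u+c-1}{c+1}c_1(\mathcal N^*)$. These two binomial coefficients have derivatives $1/c$ and $-1/(c(c+1))$ at $u=0$. Both $c_1(\Sigma)$ and $c_1(\mathcal N^*)$ equal $(-(c-1)q+O(1))H$. So the coefficient of $ut^{j-1}$ in $\Phi$ is
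\[
\frac{H^{j-1}}{(j-1)!}\cdot\Big(\frac{c_1(\Sigma)}{2c}-\frac{c_1(\mathcal N^*)}{c(c+1)}\Big)
=-\frac{(c-1)^2}{2c(c+1)(j-1)!}\,q^c+O(q^{c-1}).
\]
Take $q$ a square and $\eps=q^{-3/2}$. Then $p_j=-Cq^{c-3/2}+O(q^{c-2})$ with $C>0$, which is negative for large $q$.
\end{proof}

\begin{lem}\label{lem:graft}
Let $\beta$ be a K\"ahler class on a compact $n$-fold $Y$. Let $1\le j\le n-1$, $\lambda\in\R$ and $\eta>0$, with $\lambda\le0$ if $j=n-1$. Then there are a model $Y'\to Y$ and an effective $\Q$-divisor $G$ on $Y'$ such that $\beta-G$ is K\"ahler and
\[
\chi(Y',\beta-G;t)-\chi(Y,\beta;t)=\sum_{i=1}^nb_it^i,\qquad|b_j-\lambda|<\eta,\qquad|b_i|<\eta\ \text{ for }i>j.
\]
\end{lem}
\begin{proof}
We may assume $\lambda\ne0$. By the above, there is a local modification $(X',F)$ with $a:=-\lambda/p_j>0$. For a small rational $\delta>0$, put $N=\lfloor a\delta^{-j}\rfloor$. Choose $N$ disjoint balls of radius $\rho$ in a fixed chart of $Y$, with $\rho^2$ comparable to $N^{-1/n}$. Perform the local modification at the centre of each ball, in the centred coordinates $z/\rho$. Let $F'$ be the sum of the $N$ copies of $F$.

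Write $-\ell F=Z(g_1,\dots,g_s)$, where $\ell\ge1$ and the polynomials $g_i$ have $0$ as their only common zero. Let $\zeta$ be a cut-off function on the unit ball, equal to $1$ near $0$. The function $\ell^{-1}\zeta(z/\rho)\log\sum|g_i(z/\rho)|^2$ has complex Hessian at least $-C\rho^{-2}$. Hence $\beta-c_0\rho^2F'$ is nef, for some $c_0>0$ independent of $\delta$. Since $-F'$ is relatively ample, $\beta-\delta F'$ is K\"ahler if $\delta<c_0\rho^2$. This holds for small $\delta$, because $\rho^2$ is comparable to $\delta^{j/n}$ and $j<n$.

Take $G=\delta F'$. The class $\beta$ is trivial near the centres, and $\chi(\cO_{Y'})=\chi(\cO_Y)$. So the Hilbert polynomial changes by $-Np(\delta t)$. As $\delta\to0$, we get $b_j\to-ap_j=\lambda$ and $b_i\to0$ for $i>j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
The conditions on $c_n$ and $c_0$ are clearly necessary. The condition on $c_{n-1}$ is necessary by Theorem~\ref{thm:vol}(b), since $K_{Y_m/X}\ge0$.

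Conversely, start from a Special Fujita Approximation. Apply Lemma~\ref{lem:graft} to its $m$-th term, with $\eta=1/m$, successively for $j=n-1,n-2,\dots,1$. At stage $j$, let $\lambda$ be $c_j$ minus the current coefficient of $t^j$. If $j=n-1$ and $\lambda>0$, skip that stage; along such $m$ we have $\lambda\to0$, because the approximation is Special. Each stage changes the higher coefficients by less than $1/m$. The result is therefore a Fujita Approximation with the required limit. All the divisors we subtract are rational, which gives the last assertion.

The first assertion is the case $c_j=\langle\alpha^j\rangle\cdot\td_{n-j}(X)/j!$.
\end{proof}

\begin{exa}\label{exa:flop}
Let $X=\P(\cO\oplus\cO(1)^{\oplus2})\to\P^1$, with tautological class $\xi$ and fibre class $f$, and let $L=2\xi-f$. Let $Y$ be the blow-up of the section $C$ with normal bundle $\cO(-1)^{\oplus2}$, and let $E$ be the exceptional divisor. The class $L$ is big and movable, $L\cdot C=-1$, and $L=(L-E)+E$ is its Zariski decomposition on $Y$. Filtering by the powers of the ideal of $C$ gives
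\[
\chi(Y,L-E;t)=\chi(X,L;t)+\frac{t^3-t}{6}.
\]
The group $\mathrm{SL}_2\times\mathrm{GL}_2$ acts on $Y$ with orbits of codimension at most one. So $Y$ dominates every equivariant model of $X$. By Lemma~\ref{lem:vol}(a), every equivariant Fujita Approximation converges to $L-E$ on $Y$. Its linear coefficient then tends to $\langle L\rangle\cdot\td_2(X)-1/6$. Thus Theorem~\ref{thmC} cannot be made equivariant.
\end{exa}

\end{document}
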